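\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\BG}{\mathrm{BG}}
\newcommand{\RCD}{\mathrm{RCD}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bi-Lipschitz embeddings under lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a Riemannian $n$-manifold with Ricci curvature at least $-(n-1)$, we estimate the least distortion with which its unit balls embed in Hilbert space. A ball of volume at least $v$ embeds with distortion at most $C(n)\sqrt{\log(2+1/v)}$. The proof is a quantitative differentiation argument for the volume ratio. It also applies to singular spaces, so every compact noncollapsed Ricci limit space is bi-Lipschitz to a subset of Hilbert space. We then show that the volume hypothesis is necessary. For $n\geq 13$ the distortion can be as large as $c(\log(1/v))^{1/4}$, and there is a compact Ricci limit space with no bi-Lipschitz embedding into any Euclidean or Hilbert space. Thus the embedding theorems known under sectional curvature bounds fail for Ricci curvature.
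\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In this paper we consider complete Riemannian manifolds $M^n$, $n\geq2$, with
\begin{equation}\label{e:ric}
\Ric\geq-(n-1)\, ,
\end{equation}
together with their Gromov--Hausdorff limits. For a metric space $X$, let $c_2(X)\in[1,\infty]$ be the infimum of the numbers $L$ for which there is a map $F$ from $X$ to a Hilbert space $\cH$ with
\begin{equation}
d(x,y)\leq\|F(x)-F(y)\|\leq L\,d(x,y)\qquad\text{for all }x,y\in X\, .
\end{equation}
Balls are open and carry the restriction of the ambient distance. If $c_2(X)=\infty$, then $X$ has no bi-Lipschitz embedding into any $\R^N$.

The embedding problem for Ricci curvature asks whether \eqref{e:ric} forces unit balls to embed in a Euclidean space, or at least in Hilbert space, with distortion depending only on $n$. We show that the answer is no. We also show that, for Hilbert space, the answer becomes yes under the noncollapsing condition
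\begin{equation}\label{e:vol}
\Vol(B_1(p))\geq v>0\, .
\end{equation}
To our knowledge neither statement was known. We first describe the background and the method informally. The precise results are in Sections \ref{ss:effective} and \ref{ss:main}.

\paragraph{Sectional curvature}
Lang and Plaut \cite{LP} embedded spaces with Alexandrov curvature bounds in Euclidean space, under hypotheses on the extendability of geodesics. For manifolds with $|\sec|\leq1$, Eriksson-Bique \cite{EB} embedded unit balls in $\R^N$ with $N$ and the distortion depending only on $n$. Zolotov \cite{Zo} extended this to Alexandrov spaces with curvature bounded below. No volume bound is needed in these two theorems. The argument of \cite{Zo} rests on comparison of angles, which is not available under \eqref{e:ric}. Indeed, Colding and Naber \cite{CoN} found noncollapsed limit spaces in which angles between geodesics do not exist, even at a regular point.

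\paragraph{Ricci curvature}
Under \eqref{e:ric} balls are doubling, so by Assouad's theorem \cite{As} they embed once $d$ is replaced by $d^{1-\epsilon}$. Cheeger and Colding \cite{CC1,CC3} constructed bi-H\"older charts near the regular points of noncollapsed limit spaces. They also proved that every limit space is, up to a null set, a countable union of sets bi-Lipschitz to subsets of Euclidean spaces. The heat kernel gives Lipschitz topological embeddings into $L^2$; see \cite{AHPT}. None of these results gives a linear lower bound for all pairs of points. In the other direction, the usual obstruction to embedding comes from differentiating at almost every point \cite{Se,Ch1}. It gives nothing here, because almost every tangent cone of a limit space is Euclidean.

\paragraph{Quantitative differentiation}
Our starting point is an idea used by Cheeger, Naber and Valtorta \cite{CNV} to estimate critical sets of elliptic equations; see also \cite{CN,Ch2}. A bounded monotone quantity can change by a definite amount only a bounded number of times. Between such changes a rigidity statement holds, and one decomposes the space according to where the changes occur. In \cite{CNV} the quantity is the frequency. Here, as in \cite{CN}, it is the logarithm of the volume ratio.

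An embedding cannot afford to lose a factor at every scale, so the scheme has to be modified in two ways. First, we need a rigidity statement which is uniform over arbitrarily many scales. Like cone-splitting, it comes from comparing two base points. If the volume ratio at $x$ is almost constant between the radii $2d(x,y)$ and $R$, then a definite fraction of $B_R(x)$ is closer to $y$ than to $x$ by $d(x,y)/2$. Second, we sort pairs of points by the \emph{value} of the monotone quantity rather than by scale. A single Lipschitz map then separates all pairs with a given approximate value, and only about $\log(1/v)$ values occur. Indexing coordinates by volume has a precedent in the measured descent of Krauthgamer, Lee, Mendel and Naor \cite{KLMN}. The way we pass between scales is related to the Whitney constructions of Seo \cite{Seo} and Zolotov \cite{Zo}.

\paragraph{Collapse}
In the counterexamples the count of scales is used in the opposite direction. A Lipschitz map from the Heisenberg group to Hilbert space can, on average, stretch the center by a factor $\epsilon$ at only about $\epsilon^{-2}$ dyadic scales. This was proved by Austin, Naor and Tessera \cite{ANT}; see also \cite{CKN,LN}. We use warped products with Heisenberg symmetry, of the type introduced by Wei \cite{We} and studied in \cite{PW,Pa}. The new observation concerns the size of the parameters. If the center is visible at relative size $\epsilon$, then the negative curvature to be compensated is only of order $\epsilon^4$. The Heisenberg geometry can therefore be maintained for about $\epsilon^{-4}$ scales, which is more than an embedding permits.

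\subsection{The Volume Comparison Condition}

The embedding uses only one consequence of \eqref{e:ric}. Call a set $A$ \emph{star-shaped about $x$} if it contains every minimizing geodesic from $x$ to a point of $A$.

\begin{definition}
Let $(X,d)$ be a proper geodesic space, and let $\mu$ be a Borel measure which is positive and finite on balls. We say that $(X,d,\mu)$ satisfies $\BG(n)$ if, for every $x$ and every closed set $A$ star-shaped about $x$,
\begin{equation}\label{e:BG}
r\mapsto r^{-n}e^{-nr}\mu(A\cap B_r(x))\quad\text{is nonincreasing on }(0,\infty)\, .
\end{equation}
\end{definition}

\begin{remark}\label{r:BG}
Under \eqref{e:ric}, the Bishop--Gromov inequality in polar coordinates gives, for such $A$ and $0<t<1$,
\begin{equation}\label{e:MCP}
\mu(A\cap B_{tR}(x))\geq t\Big(\frac{\sinh tR}{\sinh R}\Big)^{n-1}\mu(A\cap B_R(x))\, ,\qquad \mu=\Vol\, .
\end{equation}
Since $\sinh tR\geq te^{-(1-t)R}\sinh R$, this implies \eqref{e:BG}. By scaling, if $\Ric\geq-(n-1)\kappa^2$, then $e^{-nr}$ can be replaced by $e^{-n\kappa r}$. Inequality \eqref{e:MCP} also follows directly from Ohta's measure contraction property $\mathrm{MCP}(-(n-1),n)$ \cite{Oh}. Hence it holds on $\RCD(-(n-1),n)$ spaces \cite{Ra}, a class which contains all limits of manifolds satisfying \eqref{e:ric}.
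\end{remark}

\subsection{The Effective Embedding Theorem}\label{ss:effective}

Our first result requires no noncollapsing. It separates the pairs of points at whose scale the volume ratio is at most $\Lambda$.

\begin{theorem}\label{t:effective}
Let $(X,d,\mu)$ satisfy $\BG(n)$, with $\mu(B_1(p))=1$, and let $\Lambda\geq2$. Then there is a map $F$ from $B_1(p)$ to a Hilbert space such that:
\begin{enumerate}
\item $F$ is Lipschitz with constant at most $C(n)\sqrt{\log\Lambda}$.
\item If $r=d(x,y)>0$ and $\mu(B_r(x))\leq\Lambda r^n$, then $\|F(x)-F(y)\|\geq r$.
\end{enumerate}
\end{theorem}

\begin{remark}
In this generality the square root is optimal. The sub-Riemannian Heisenberg group satisfies $\mathrm{MCP}(0,5)$ \cite{Ju}, and $\mu(B_r)=r^4$. Theorem \ref{t:effective} then embeds $r$-separated subsets of its unit ball with distortion $C\sqrt{\log(1/r)}$, which cannot be improved \cite{ANT}.
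\end{remark}

\subsection{The Main Estimates on the Distortion}\label{ss:main}

\paragraph{Noncollapsed spaces}
Write $\omega_n$ for the volume of the unit ball of $\R^n$.

\begin{theorem}\label{t:noncollapsed}
Let $M^n$ be a complete Riemannian manifold.
\begin{enumerate}
\item If \eqref{e:ric} and \eqref{e:vol} hold, then
\begin{equation}\label{e:upper}
c_2(B_1(p))\leq C(n)\sqrt{\log(2+1/v)}\, .
\end{equation}
The same estimate holds for $\RCD(-(n-1),n)$ spaces whose measure is the Hausdorff measure $H^n$, and in particular for noncollapsed limit spaces.
\item For every $\epsilon>0$ there is $\kappa(n,\epsilon)>0$ such that if $\Ric\geq-(n-1)\kappa^2$ and $\Vol(B_1(p))\geq(1-\kappa)\omega_n$, then for distinct $x,y\in B_\kappa(p)$,
\begin{equation}\label{e:almost}
\Big|\frac{n}{\omega_n}\int_{B_1(p)}\frac{|d(x,z)-d(y,z)|^2}{d(x,y)^2}\,d\Vol(z)-1\Big|\leq\epsilon\, .
\end{equation}
\end{enumerate}
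\end{theorem}

\begin{remark}
The second item says that, when the volume is almost maximal, a multiple of the map $x\mapsto d(x,\cdot)$ embeds $B_\kappa(p)$ in $L^2(B_1(p))$ with distortion close to $1$.
\end{remark}

\begin{corollary}\label{c:global}
If $M^n$ is complete, $\Ric\geq0$ and $\Vol(B_R(p))\geq vR^n$ for all $R$, then $c_2(M)\leq C(n)\sqrt{\log(2+1/v)}$. Also, $c_2(X)<\infty$ for every compact $\RCD(K,n)$ space $(X,d,H^n)$.
\end{corollary}

\paragraph{Collapsed spaces}
Without \eqref{e:vol}, both conclusions of the corollary fail.

\begin{theorem}\label{t:collapsed}
Let $n\geq13$.
\begin{enumerate}
\item There is a complete metric on $\R^n$ with $\Ric\geq0$, and a point $o$, such that for a universal $c>0$,
\begin{equation}\label{e:lower}
c_2(B_R(o))\geq c\,(\log R)^{1/4}\qquad\text{for all }R\geq2\, .
\end{equation}
\item There is a sequence of closed $n$-manifolds satisfying \eqref{e:ric} which converges to a compact space $X_\infty$, and a point $o_\infty\in X_\infty$, such that $c_2(B_r(o_\infty))=\infty$ for every $r>0$.
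\end{enumerate}
\end{theorem}

\begin{remark}
After rescaling to radius one, the ball in \eqref{e:lower} has volume at least $c(n)R^{-n}$. So for $n\geq13$ and small $v$, the worst distortion under \eqref{e:ric} and \eqref{e:vol} lies between $c(\log(1/v))^{1/4}$ and $C(\log(1/v))^{1/2}$. We do not determine the exact exponent. We also leave open whether, in the noncollapsed case, the target can be taken finite dimensional.
\end{remark}

The embeddings are constructed in Section \ref{s:non}, and the examples in Section \ref{s:col}. The two sections can be read independently.

\section{Noncollapsed spaces}\label{s:non}

Until Section \ref{ss:manifolds}, $(X,d,\mu)$ satisfies $\BG(n)$ and $\mu(B_1(p))=1$. Throughout this section, $c$ and $C$ are positive constants depending only on $n$.

\subsection{The Logarithmic Volume Ratio}

\begin{definition}
For $x\in X$ and $r>0$, set
\begin{equation}
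N(x,r)=-\log\big(r^{-n}e^{-nr}\mu(B_r(x))\big)\, .
\end{equation}
\end{definition}

Taking $A=X$ in \eqref{e:BG}, we see that $N(x,r)$ is nondecreasing in $r$. In particular,
\begin{equation}\label{e:doubling}
\mu(B_R(x))\leq(R/r)^ne^{nR}\mu(B_r(x))\qquad\text{for }0<r\leq R\, .
\end{equation}
We need to know how $N$ depends on the center.

\begin{lemma}\label{l:center}
There is $C_0(n)$ such that $|N(x,4)|\leq C_0$ for $x\in B_1(p)$. Moreover, if $0<r\leq4$ and $d(x,w)\leq\eta r$, then
\begin{equation}\label{e:center}
N(x,r)\leq N(w,r)+5n\eta\, .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $B_1(p)\subseteq B_4(x)\subseteq B_5(p)$ and \eqref{e:doubling}. For the second, $B_r(w)\subseteq B_{(1+\eta)r}(x)$, so
\[
N(x,r)\leq N(x,(1+\eta)r)\leq N(w,r)+n\log(1+\eta)+n\eta r\, .\qedhere
\]
\end{proof}

\subsection{Quantitative Rigidity for Pairs of Points}

The following observation lets us apply volume comparison to a difference of distance functions.

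\begin{lemma}\label{l:star}
For $x,y\in X$ and $t\in\R$, the closed set $\{z:d(x,z)-d(y,z)\leq t\}$ is star-shaped about $x$.
\end{lemma}

\begin{proof}
If $w$ lies on a minimizing geodesic from $x$ to $z$, then
\[
d(x,w)-d(y,w)=d(x,z)-d(w,z)-d(y,w)\leq d(x,z)-d(y,z)\, .\qedhere
\]
\end{proof}

From now on we fix
\begin{equation}
\delta=\tfrac14\,12^{-n}e^{-6n}\, ,\qquad \eta=\frac{\delta}{5n}\, .
\end{equation}
In the next statement the ratio $R/r$ may be arbitrarily large.

\begin{proposition}\label{p:rigid}
Let $r=d(x,y)>0$ and $2r\leq R\leq4$. Suppose that $N(x,R)-N(x,2r)\leq2\delta$. Then the set
\begin{equation}\label{e:G}
G=\{z\in B_R(x):d(x,z)-d(y,z)>r/2\}
\end{equation}
satisfies $\mu(G)\geq\delta\,\mu(B_R(x))$.
\end{proposition}

\begin{proof}
Let $A=\{z:d(x,z)-d(y,z)\leq r/2\}$. The ball $B_{r/4}(y)$ lies in $B_{2r}(x)$ and is disjoint from $A$. Since $3r\leq6$, \eqref{e:doubling} gives
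\[
\mu(B_{r/4}(y))\geq4\delta\,\mu(B_{3r}(y))\geq4\delta\,\mu(B_{2r}(x))\, .
\]
By Lemma \ref{l:star} we may apply \eqref{e:BG} to $A$. This yields
\[
\frac{\mu(A\cap B_R(x))}{\mu(B_R(x))}\leq e^{N(x,R)-N(x,2r)}\,\frac{\mu(A\cap B_{2r}(x))}{\mu(B_{2r}(x))}
\leq e^{2\delta}(1-4\delta)\leq e^{-2\delta}\leq1-\delta\, .\qedhere
\]
\end{proof}

\subsection{The Volume Decomposition}

We sort the ordered pairs of distinct points of $B_1(p)$ into the classes
\begin{equation}
\mathcal P_s=\{(x,y):s-\delta<N(x,2d(x,y))\leq s\}\, ,\qquad s\in\delta\Z\, .
\end{equation}
By Lemma \ref{l:center}, $\mathcal P_s$ is empty for $s>C_0+\delta$. One class can contain pairs at infinitely many scales. Nevertheless it is separated by one map.

\begin{lemma}[Decomposition Lemma]\label{l:dec}
For each $s\in\delta\Z$ with $s\leq C_0+\delta$ there is a map $F_s:B_1(p)\to\R\oplus L^2(\mu)$ such that:
\begin{enumerate}
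\item $\|F_s(x)-F_s(y)\|\leq C\,d(x,y)$ for all $x,y\in B_1(p)$.
\item $\|F_s(x)-F_s(y)\|\geq c\,d(x,y)$ for all $(x,y)\in\mathcal P_s$.
\end{enumerate}
\end{lemma}

We first deduce the effective embedding theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{t:effective}]
Let $I=\delta\Z\cap[-\log\Lambda,C_0+\delta]$, and put $F=c^{-1}\bigoplus_{s\in I}F_s$, with $c$ as in Lemma \ref{l:dec}. Since $I$ has at most $C\log\Lambda$ elements, the Lipschitz constant of $F$ is at most $C\sqrt{\log\Lambda}$. If $r=d(x,y)>0$ and $\mu(B_r(x))\leq\Lambda r^n$, then
\[
-\log\Lambda\leq N(x,r)\leq N(x,2r)\leq C_0\, .
\]
Hence $(x,y)\in\mathcal P_s$ for some $s\in I$, and $\|F(x)-F(y)\|\geq r$.
\end{proof}

\paragraph{Proof of the Decomposition Lemma}
Fix $s$. We would like to use the radius at which $N(x,\cdot)$ crosses the level $s$. This radius may vary wildly with $x$, so we take its Lipschitz envelope.

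\begin{definition}
For $x\in B_1(p)$, let $R_s(x)$ be the supremum of $0$ and of all the numbers
\begin{equation}
\rho-\eta^{-1}d(x,w)\, ,\qquad\text{where }w\in B_1(p),\ 0<\rho\leq4,\ N(w,\rho)\leq s\, .
\end{equation}
\end{definition}

The function $R_s$ takes values in $[0,4]$ and is $\eta^{-1}$-Lipschitz. Choosing $w=x$ shows that
\begin{equation}\label{e:reach}
0<\rho\leq4\ \text{ and }\ N(x,\rho)\leq s\quad\Longrightarrow\quad R_s(x)\geq\rho\, .
\end{equation}

\begin{lemma}\label{l:radius}
If $R=R_s(x)>0$, then $N(x,R)\leq s+\delta$ and
\begin{equation}\label{e:mass}
c\,e^{-s}R^n\leq\mu(B_R(x))\leq\mu(B_{2R}(x))\leq C\,e^{-s}R^n\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<R'<R$. There is a pair $(w,\rho)$ as in the definition with $\rho-\eta^{-1}d(x,w)>R'$. Then $\rho>R'$ and $d(x,w)\leq\eta\rho$, so \eqref{e:center} gives $N(x,R')\leq N(x,\rho)\leq s+\delta$. Letting $R'\uparrow R$ proves the first claim, and with it the lower bound in \eqref{e:mass}.

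If $R\leq2$, then $N(x,2R)>s$ by \eqref{e:reach}. If $R>2$, then $N(x,2R)\geq N(x,4)\geq s-2C_0-\delta$. In both cases the upper bound follows.
\end{proof}

For $\rho>0$ define $K_{x,\rho}\in L^2(\mu)$ by
\[
K_{x,\rho}(z)=\rho^{-n/2}\big(\rho-d(x,z)\big)_+\, ,
\]
and let $K_{x,0}=0$. Directly from the formula, for $R/2\leq R'\leq2R$ we have at every point of $X$
\begin{equation}\label{e:K}
|K_{x,R}-K_{y,R}|\leq R^{-n/2}d(x,y)\, ,\qquad |K_{y,R}-K_{y,R'}|\leq C_1R^{-n/2}|R-R'|\, ,
\end{equation}
where $C_1=C_1(n)\geq1$. We set
\begin{equation}
F_s(x)=\big(R_s(x),\ e^{s/2}K_{x,R_s(x)}\big)\, .
\end{equation}
By \eqref{e:mass}, $\|F_s(x)\|\leq CR_s(x)$. In the rest of the proof we write $r=d(x,y)$, $R=R_s(x)$ and $R'=R_s(y)$, so that $|R-R'|\leq r/\eta$.

\paragraph{The upper bound}
By symmetry we may assume $R'\leq R$. If $r\geq\eta R/2$, then
\[
\|F_s(x)-F_s(y)\|\leq C(R+R')\leq Cr\, .
\]
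If $r<\eta R/2$, then $R'\geq R/2$, and both $K_{x,R}$ and $K_{y,R'}$ vanish outside $B_{2R}(x)$. By \eqref{e:K} and \eqref{e:mass},
\[
e^{s/2}\|K_{x,R}-K_{y,R'}\|_{L^2}\leq Ce^{s/2}R^{-n/2}\,r\,\mu(B_{2R}(x))^{1/2}\leq Cr\, .
\]
This proves the first assertion of Lemma \ref{l:dec}.

\paragraph{The lower bound}
Let $(x,y)\in\mathcal P_s$. By \eqref{e:reach} we have $2r\leq R\leq4$, and by Lemma \ref{l:radius},
\[
N(x,R)-N(x,2r)\leq(s+\delta)-(s-\delta)=2\delta\, .
\]
Proposition \ref{p:rigid} and \eqref{e:mass} show that the set $G$ in \eqref{e:G} has $\mu(G)\geq ce^{-s}R^n$.

If $|R-R'|\geq r/(4C_1)$, the first coordinate of $F_s$ already separates $x$ and $y$. Otherwise $R/2\leq R'\leq2R$. On $G$ we have $K_{y,R}-K_{x,R}\geq R^{-n/2}r/2$, so \eqref{e:K} gives
\[
K_{y,R'}-K_{x,R}\geq\tfrac14R^{-n/2}r\qquad\text{on }G\, .
\]
Therefore $\|F_s(x)-F_s(y)\|\geq\frac14e^{s/2}R^{-n/2}r\,\mu(G)^{1/2}\geq cr$. This completes the proof of Lemma \ref{l:dec}.\qed

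\subsection{Proofs of Theorem \ref{t:noncollapsed} and Corollary \ref{c:global}}\label{ss:manifolds}

\begin{proof}[Proof of Theorem \ref{t:noncollapsed}]
(1) Bishop's inequality gives $\Vol(B_r(x))\leq Cr^n$ for $r\leq2$. The same holds on $\RCD(-(n-1),n)$ spaces with measure $H^n$; see \cite{DG}. Apply Theorem \ref{t:effective} with $\mu=\Vol/\Vol(B_1(p))$ and $\Lambda=2+C/v$. Its second item then covers every pair of points.

(2) Suppose that \eqref{e:almost} fails for $x_i,y_i\in B_{\kappa_i}(p_i)\subseteq M_i$, where the hypotheses hold with $\kappa_i\to0$. Put
\[
r_i=d(x_i,y_i)\, ,\qquad u_i=\frac{d(x_i,\cdot)-d(y_i,\cdot)}{r_i}\in[-1,1]\, .
\]
By volume comparison, $\Vol(B_\rho(x_i))/(\omega_n\rho^n)\to1$ uniformly for $0<\rho\leq1+\kappa_i$, and likewise at $y_i$. In particular the unit balls about $p_i$, $x_i$ and $y_i$ differ by sets of volume $o(1)$.

We use the almost maximal volume theorem \cite{Co,CC1}: if the lower Ricci bounds of a sequence of pointed $n$-manifolds tend to zero, and the ball of each fixed radius about the base point has volume tending to the Euclidean value, then the sequence converges to $\R^n$ in the pointed measured Gromov--Hausdorff sense. This applies to $(M_i,r_i^{-1}d,x_i)$. Along a subsequence, $y_i$ converges to a unit vector $e$.

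Fix $t\in\R$ and $L>1$. By Lemma \ref{l:star} and Remark \ref{r:BG},
\begin{align*}
\limsup_i\Vol(\{u_i\leq t\}\cap B_1(x_i))&\leq\limsup_i\,(Lr_i)^{-n}\Vol(\{u_i\leq t\}\cap B_{Lr_i}(x_i))\\
&\leq L^{-n}\,\big|\{w\in\R^n:|w|\leq L,\ |w|-|w-e|\leq t\}\big|\, .
\end{align*}
As $L\to\infty$ the right side tends to $\omega_nP(t)$, where $P$ is the distribution function of $\xi\cdot e$ for $\xi$ uniform on $S^{n-1}$. This function is continuous. Exchanging $x_i$ and $y_i$ gives
\[
\limsup_i\Vol(\{u_i\geq t\}\cap B_1(y_i))\leq\omega_nP(-t)=\omega_n(1-P(t))\, .
\]
Together the two bounds show that $\Vol(\{u_i\leq t\}\cap B_1(p_i))\to\omega_nP(t)$ for every $t$. The mean of $(\xi\cdot e)^2$ is $1/n$, so $\int_{B_1(p_i)}u_i^2\to\omega_n/n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:global}]
In the first case, scaling gives embeddings $F_j$ of $B_j(p)$ with the same constants, and we may take $F_j(p)=0$. By the Arzel\`a--Ascoli theorem, the kernels $\langle F_j(x),F_j(y)\rangle$ converge along a subsequence to a positive semidefinite kernel on $M$. This kernel equals $\langle F(x),F(y)\rangle$ for some map $F$ into a Hilbert space, and $F$ has the same bounds.

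In the second case, rescale so that $K\geq-(n-1)$, and choose a finite $\frac18$-dense set $\{p_j\}$. Let $F_j$ embed $B_1(p_j)$. Let $\chi_j$ be a Lipschitz function equal to $1$ on $B_{3/4}(p_j)$ and to $0$ outside $B_{7/8}(p_j)$. The map $x\mapsto(\chi_j(x)F_j(x),d(x,p_j))_j$ is Lipschitz. Given $x$, choose $p_j$ with $d(x,p_j)\leq\frac18$. If $d(x,y)\leq\frac12$, then $\chi_j=1$ at both points and $F_j$ separates them. Otherwise $d(y,p_j)-d(x,p_j)\geq d(x,y)/2$.
\end{proof}

\section{Collapsed spaces}\label{s:col}

In this section all constants are universal. Let $\Hs$ be $\R^3$ with the product
\begin{equation}
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy')\, .
\end{equation}
The forms $dx$, $dy$ and $\vartheta=dz-x\,dy$ are left invariant. The dilations $D_\lambda(x,y,z)=(\lambda x,\lambda y,\lambda^2z)$ are automorphisms. The integer points form a lattice $\Hs_\Z$, and right multiplication by the standard basis vectors is given by
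\[
ge_1=(x+1,y,z)\, ,\qquad ge_2=(x,y+1,z+x)\, ,\qquad ge_3^k=(x,y,z+k)\, .
\]

\subsection{Counting Scales in the Heisenberg Group}

The following inequality is due to Austin, Naor and Tessera \cite{ANT}. We include a short proof by the commutator form of the uncertainty principle.

\begin{lemma}\label{l:ANT}
For every finitely supported $\psi:\Hs_\Z\to\cH$,
\begin{equation}\label{e:ANT}
\sum_{k\geq1}\frac1{k^2}\sum_g\|\psi(ge_3^k)-\psi(g)\|^2\leq C\sum_{i=1,2}\sum_g\|\psi(ge_i)-\psi(g)\|^2\, .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat scalar functions. Take the Fourier series in $z$, with dual variable $t$. For fixed $t$, right translation by $e_3$ becomes multiplication by $e^{it}$. The translations by $e_1,e_2$ become the unitary operators
\[
U\phi(x,y)=\phi(x+1,y)\, ,\qquad V\phi(x,y)=e^{ixt}\phi(x,y+1)
\]
on $\ell^2(\Z^2)$, and $UV=e^{it}VU$. Put $w=|e^{it}-1|\leq2$ and $E=\|(U-1)\phi\|^2+\|(V-1)\phi\|^2$. The identity
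\[
(U-1)(V-1)-(V-1)(U-1)=(e^{it}-1)VU
\]
and the Cauchy--Schwarz inequality give $w|\langle VU\phi,\phi\rangle|\leq E$. Also,
\[
\operatorname{Re}\langle VU\phi,\phi\rangle=\|\phi\|^2-\tfrac12\|(VU-1)\phi\|^2\geq\|\phi\|^2-E\, .
\]
Hence $w\|\phi\|^2\leq3E$. Since
\[
\sum_{k\geq1}k^{-2}|e^{ikt}-1|^2\leq\sum_{k\geq1}\min(w^2,4k^{-2})\leq Cw\, ,
\]
integration in $t$ proves \eqref{e:ANT}.
\end{proof}

We record the consequence in a finite form, which will pass to Gromov--Hausdorff limits. For an integer $m\geq16$, let $\Gamma_m=\{(x,y,z)\in\Hs_\Z:|x|,|y|\leq m,\ |z|\leq m^2\}$.

\begin{definition}\label{d:box}
An \emph{$(m,\epsilon)$-box} of mesh $\sigma>0$ and center $o$ in a metric space $X$ is a map $\Phi:\Gamma_m\to X$ with $\Phi(0)=o$ such that, whenever the arguments lie in $\Gamma_m$:
\begin{enumerate}
\item $d(\Phi(ge_i),\Phi(g))\leq3\sigma$ for $i=1,2$.
\item $d(\Phi(g),o)\leq5m\sigma$.
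\item $d(\Phi(ge_3^k),\Phi(g))\geq\epsilon\sqrt k\,\sigma$ for $m\leq k\leq m^2$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:box}
If $X$ contains an $(m,\epsilon)$-box, then $c_2(X)\geq c\,\epsilon\sqrt{\log m}$.
\end{proposition}

\begin{proof}
Rescale so that $\sigma=1$. Let $F:X\to\cH$ be $1$-Lipschitz, with $F(o)=0$ and $\|F(u)-F(u')\|\geq L^{-1}d(u,u')$. Fix a Lipschitz function $\chi_0:\R\to[0,1]$ equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $(-1,1)$. Put
\[
\chi(x,y,z)=\chi_0(x/m)\,\chi_0(y/m)\,\chi_0(z/m^2)\, .
\]
Then $|\chi(ge_i)-\chi(g)|\leq C/m$ for $i=1,2$. For $i=2$ this uses the fact that both values vanish unless $|x|\leq m$.

Let $\psi=\chi\cdot(F\circ\Phi)$ on $\Gamma_m$, and $\psi=0$ elsewhere. Properties 1 and 2 give $\|\psi(ge_i)-\psi(g)\|\leq C$ for all $g$, so the right side of \eqref{e:ANT} is at most $Cm^4$. On the left side keep only the terms with $m\leq k\leq m^2/4$, $|x|,|y|\leq m/2$ and $|z|\leq m^2/4$. For these, $\chi(g)=\chi(ge_3^k)=1$. By property 3 their sum is at least
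\[
c\,m^4\sum_{m\leq k\leq m^2/4}\frac{\epsilon^2}{L^2k}\geq c\,m^4\,\frac{\epsilon^2\log m}{L^2}\, .
\]
Hence $L\geq c\,\epsilon\sqrt{\log m}$.
\end{proof}

\subsection{The Warped Metrics}

Fix a parameter $T\geq0$. For $r\geq0$ put $q=1+r^2$ and $\tau=\frac12\log q$. Define
\begin{gather}
\alpha(\tau)=\big(10^4+(\tau-T)^2\big)^{-1/2}\, ,\\
f=r\,q^{-1/4}\, ,\qquad a=\exp\Big(-\int_0^\tau\alpha\Big)\, ,\qquad b=\alpha^{1/2}a^2q^{-1/2}\, .\label{e:fab}
\end{gather}
We regard $f,a,b$ as functions of $r$. Primes denote derivatives in $r$, and dots derivatives in $\tau$. Using polar coordinates on $\R^{10}$, we equip $\R^{10}\times\Hs$ with the metric
\begin{equation}\label{e:metric}
g_T=dr^2+f^2g_{S^9}+a^2(dx^2+dy^2)+b^2\vartheta^2\, .
\end{equation}
It is smooth, because $f/r$, $a$ and $b$ are smooth positive functions of $r^2$ and $f'(0)=1$. It is complete, because $r$ is $1$-Lipschitz and $\Hs$ acts by isometries, cocompactly on each set $\{r\leq\ell\}$.

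\begin{proposition}\label{p:ric}
For every $T\geq0$, the metric $g_T$ has nonnegative Ricci curvature, and the functions $a$ and $b$ are decreasing.
\end{proposition}

\begin{proof}
We have $\alpha\leq\frac1{100}$ and $\dot\alpha/\alpha=-(\tau-T)\alpha^2$. Hence $|\dot\alpha|\leq\alpha^2$ and $|\frac d{d\tau}(\dot\alpha/\alpha)|\leq\alpha^2$. Put
\[
\beta=-\frac d{d\tau}\log b=1+2\alpha-\frac{\dot\alpha}{2\alpha}\, ,\qquad\text{so that}\qquad 1\leq\beta\leq1.03\, ,\quad|\dot\beta|\leq\tfrac1{100}\, .
\]
For $(h,\nu)=(a,\alpha)$ and $(h,\nu)=(b,\beta)$, differentiation gives
\begin{equation}\label{e:der}
\frac{h'}h=-\frac{\nu r}q\, ,\qquad\frac{h''}h=\frac{(\nu^2+\nu-\dot\nu)r^2-\nu}{q^2}\, ,\qquad
\frac{f'}f=\frac{2+r^2}{2rq}\, ,\qquad\frac{f''}f=-\frac{6+r^2}{4q^2}\, .
\end{equation}
In particular $a',b'<0$ for $r>0$, and $0<f'\leq1$.

The group $O(10)$ and the automorphisms $(x,y,z)\mapsto(-x,y,-z)$ and $(x,y,z)\mapsto(x,-y,-z)$ act by isometries. It follows that $\Ric$ is diagonal in an orthonormal frame consisting of $\partial_r$, vectors $E$ tangent to $S^9$, and the vectors $E_1,E_2,E_3$ dual to $a\,dx$, $a\,dy$, $b\,\vartheta$. Since $[E_1,E_2]=ba^{-2}E_3$, the Heisenberg factor of a slice $\{r=\text{const}\}$ has Ricci eigenvalues $\frac{b^2}{2a^4}(-1,-1,1)$. By \eqref{e:fab}, $\frac{b^2}{2a^4}=\frac\alpha{2q}$. With $H=9f'/f+2a'/a+b'/b$, the Gauss and Riccati equations give
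\begin{equation}\label{e:ricci}
\begin{aligned}
\Ric(\partial_r,\partial_r)&=-9\frac{f''}f-2\frac{a''}a-\frac{b''}b\, ,\\
\Ric(E,E)&=-\frac{f''}f+8\,\frac{1-(f')^2}{f^2}-\frac{f'}f\Big(2\frac{a'}a+\frac{b'}b\Big)\, ,\\
\Ric(E_i,E_i)&=-\frac{b^2}{2a^4}-\Big(\frac{a'}a\Big)'-\frac{a'}aH\qquad(i=1,2)\, ,\\
\Ric(E_3,E_3)&=\frac{b^2}{2a^4}-\Big(\frac{b'}b\Big)'-\frac{b'}bH\, .
\end{aligned}
\end{equation}
Each of the three terms in the second line is nonnegative. Substituting \eqref{e:der} in the other lines, we find
\begin{align*}
q^2\Ric(\partial_r,\partial_r)&=\tfrac{27}2+2\alpha+\beta+\big[\tfrac94-2(\alpha^2+\alpha-\dot\alpha)-(\beta^2+\beta-\dot\beta)\big]r^2\, ,\\
q^2\Ric(E_i,E_i)&=\tfrac{19}2\alpha+\big[\alpha(3-2\alpha-\beta)+\dot\alpha\big]r^2\, ,\\
q^2\Ric(E_3,E_3)&=\tfrac12\alpha q+10\beta+\big[\beta(\tfrac72-2\alpha-\beta)+\dot\beta\big]r^2\, .
\end{align*}
The three brackets are at least $\frac1{10}$, $\alpha$ and $2$ respectively. This proves the claim for $r>0$, and hence everywhere.
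\end{proof}

\subsection{Distances on the Central Orbit}

We identify $\Hs$ with the orbit $\{r=0\}$, and write $o$ for its identity element.

\begin{lemma}\label{l:dist}
Let $g=(x,y,z)\in\Hs$ and $\ell>0$. Then
\begin{equation}\label{e:distup}
d(o,g)\leq2\ell+a(\ell)(|x|+|y|)+b(\ell)|z|\, .
\end{equation}
If $d(o,g)<\ell$, then
\begin{equation}\label{e:distlow}
|x|,|y|\leq\frac\ell{a(\ell)}\, ,\qquad|z|\leq\frac{2\ell}{b(\ell)}\, .
\end{equation}
Both statements use only the metric on $\{r\leq\ell\}$.
\end{lemma}

\begin{proof}
For \eqref{e:distup}, move radially to $\{r=\ell\}$, change the coordinates $y$, $x$, $z$ one at a time in this order, and return.

A curve from $o$ of length less than $\ell$ stays in $\{r\leq\ell\}$, where $a\geq a(\ell)$ and $b\geq b(\ell)$. Along it, $\int|dx|$ and $\int|dy|$ are at most $\ell/a(\ell)$, and $\int|\vartheta|\leq\ell/b(\ell)$. From $dz=\vartheta+x\,dy$ we get $|z|\leq\ell/b(\ell)+\ell^2/a(\ell)^2$. Finally, $b(\ell)\leq a(\ell)^2/\ell$ by \eqref{e:fab}.
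\end{proof}

\begin{proposition}\label{p:window}
There are universal constants $m_0$ and $c_0>0$ with the following property. Let $m\geq m_0$ and $\sigma\geq1$, and suppose that
\begin{equation}\label{e:window}
\frac1{3\log m}\leq\alpha(\tau(r))\leq\frac2{\log m}\qquad\text{for }\sigma\leq r\leq m\sigma\, .
\end{equation}
Then the central orbit contains an $(m,\epsilon_m)$-box of mesh $\sigma$ and center $o$, where $\epsilon_m=c_0(\log m)^{-1/4}$. The proof uses only the $\Hs$-invariance of the metric and its form on $\{r\leq m\sigma\}$.
\end{proposition}

\begin{proof}
Let $\lambda=\sigma/a(\sigma)$, and let $\Phi$ be the restriction of $D_\lambda$ to $\Gamma_m$. By left invariance, $d(\Phi(gg'),\Phi(g))=d(o,D_\lambda g')$. Property 1 of Definition \ref{d:box} follows from \eqref{e:distup} with $\ell=\sigma$. Property 2 follows with $\ell=m\sigma$, because $a(m\sigma)\leq a(\sigma)$ and $b(m\sigma)\leq a(\sigma)^2/(m\sigma)$.

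We turn to property 3. Since $\tau(m\sigma)-\tau(\sigma)\leq\log m$, \eqref{e:window} gives $a(m\sigma)\geq e^{-2}a(\sigma)$. Hence there is a universal $c_1\in(0,1)$ such that
\[
b(\ell)\geq c_1(\log m)^{-1/2}\,\frac{a(\sigma)^2}\ell\qquad\text{for }\sigma\leq\ell\leq m\sigma\, .
\]
Set $c_0=\frac12\sqrt{c_1}$. Let $m\leq k\leq m^2$ and $\ell=\epsilon_m\sqrt k\,\sigma$. If $m_0$ is large, then $\sigma\leq\ell\leq m\sigma$. If we had $d(o,D_\lambda e_3^k)<\ell$, then \eqref{e:distlow} would give
\[
k\lambda^2\leq\frac{2\ell}{b(\ell)}\leq\frac2{c_1}(\log m)^{1/2}\epsilon_m^2\,k\lambda^2=\tfrac12k\lambda^2\, .
\]
This is impossible, so property 3 holds.
\end{proof}

\begin{remark}\label{r:box}
By Proposition \ref{p:box}, a space containing such a box has $c_2\geq c(\log m)^{1/4}$.
\end{remark}

\subsection{Proof of Theorem \ref{t:collapsed}}

It is enough to treat $n=13$. In higher dimensions, take the product with $\R^{n-13}$ in the first part, and with a fixed flat torus in the second.

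\paragraph{The open manifold}
Take $T=0$ and $\sigma=m$. For $m\leq r\leq m^2$ we have $\log m\leq\tau\leq2\log m+1$, so \eqref{e:window} holds for all large $m$. The resulting box lies in $B_{6m^2}(o)$. Choosing $m=\lfloor\sqrt{R/6}\rfloor$ in Remark \ref{r:box} proves \eqref{e:lower} for large $R$. For the remaining $R\geq2$ it holds after decreasing $c$.

\paragraph{The closed manifolds}
Now let $T$ be large and put $R=e^T$. Fix a smooth function $\rho_0$ on $[0,4]$ with $|\rho_0'|\leq1$ such that
\[
\rho_0(t)=t\ \text{ on }[0,1]\, ,\qquad1\leq\rho_0\leq2\ \text{ on }[1,3]\, ,\qquad\rho_0(t)=4-t\ \text{ on }[3,4]\, .
\]
In \eqref{e:metric}, restrict $r$ to $[0,4R]$ and compose $f,a,b$ with $\rho(r)=R\rho_0(r/R)$. This defines a smooth $\Hs$-invariant metric on $\widetilde M_T=S^{10}\times\Hs$. It equals $g_T$ on $\{r\leq R\}$, and $\{r\geq3R\}$ is isometric to that region.

On $\{R\leq r\leq3R\}$, by \eqref{e:der}, each new warping function $h$ satisfies $|h'/h|\leq C/R$ and $|h''/h|\leq C/R^2$. There we also have $|(f\circ\rho)'|\leq1$ and $b^2/a^4\leq R^{-2}$. Formulas \eqref{e:ricci} hold for arbitrary warping functions, so
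\begin{equation}\label{e:ricclosed}
\Ric\geq-CR^{-2}\qquad\text{on }\widetilde M_T\, .
\end{equation}

Let $\lambda_T=R/a(R)$, and let $M_T$ be the quotient of $\widetilde M_T$ by the left action of $D_{\lambda_T}\Hs_\Z$. This is a closed manifold. Every point of $\widetilde M_T$ is within $4R$ of the central orbit. Every point of that orbit is equivalent to a point of $[0,\lambda_T]^2\times[0,\lambda_T^2]$, and such a point is within $5R$ of $o$ by \eqref{e:distup} with $\ell=R$. Thus
\begin{equation}\label{e:diam}
\operatorname{diam}M_T\leq18R\, .
\end{equation}

We next check that the quotient does not change distances near $o$. Since $0\leq\tau(R)-T\leq1$, we have $b(R)\geq a(R)^2/(20R)$. Suppose that a lattice element $(x,y,z)$ moves $o$ by less than $R/50$. Then \eqref{e:distlow} and the monotonicity of $a$ and $b$ give
\[
|x|,|y|\leq\frac{\lambda_T}{50}\, ,\qquad|z|\leq\frac{R}{25\,b(R)}\leq\frac45\lambda_T^2\, ,
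\]
so the element is trivial. Consequently the projection to $M_T$ preserves distances on $B_{R/200}(o)$.

\paragraph{The limit space}
Multiply distances on $M_T$ by $C_2/R$, where $C_2$ is a large universal constant. By \eqref{e:ricclosed} and \eqref{e:diam}, the rescaled manifolds satisfy \eqref{e:ric} and have diameter at most $18C_2$. By Gromov's compactness theorem they converge, along a sequence $T\to\infty$, to a compact space $X_\infty$, and the images of $o$ converge to a point $o_\infty$.

Fix a large integer $m>1000$. For $R\geq m^2$ put $\sigma=R/m^2$. If $\sigma\leq r\leq m\sigma$, then
\[
\log m-1\leq T-\tau(r)\leq2\log m\, ,
\]
so \eqref{e:window} holds. As $m\sigma\leq R$, Proposition \ref{p:window} gives an $(m,\epsilon_m)$-box in $\widetilde M_T$. It lies within distance $5R/m<R/200$ of $o$. It therefore projects to an $(m,\epsilon_m)$-box in the rescaled $M_T$, of mesh $C_2/m^2$.

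This mesh does not depend on $T$, the set $\Gamma_m$ is finite, and the conditions of Definition \ref{d:box} are closed. Passing to a further subsequence, we obtain an $(m,\epsilon_m)$-box in $X_\infty$ within distance $5C_2/m$ of $o_\infty$. Given $r>0$, Remark \ref{r:box} now yields $c_2(B_r(o_\infty))\geq c(\log m)^{1/4}$ for all large $m$. Hence $c_2(B_r(o_\infty))=\infty$.\qed

\end{document}
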